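\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\hW}{\widehat W}
\newcommand{\tX}{\widetilde X}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rigidity of K\"ahler manifolds homotopic to negatively curved manifolds]
{Rigidity of compact K\"ahler manifolds homotopic to negatively curved
Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

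\begin{abstract}
We prove that a compact K\"ahler manifold of complex dimension at least two
with the homotopy type of a closed negatively curved Riemannian manifold has
no nontrivial deformations, small or large, and is defined over a number
field. This establishes the deformation form of Yau's rigidity conjecture in
all dimensions. We also prove that, in each dimension at least two, only
finitely many compact complex manifolds of given Euler characteristic carry
a K\"ahler metric of negative sectional curvature.
\end{abstract}

\maketitle

\section{Introduction}

The following conjecture of S.-T. Yau goes back to the 1970s (see
\cite{CY18}).

\medskip
\noindent\textbf{Conjecture.} A compact K\"ahler manifold of complex
dimension at least two with negative Riemannian sectional curvature has a
unique complex structure, up to biholomorphism and conjugation.
\medskip

Calabi and Vesentini \cite{CV60} showed that compact ball quotients of
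dimension at least two cannot be deformed. Uniqueness was proved by Yau
\cite{Yau77} for quotients of the $2$-ball, by Siu \cite{Siu80} among
K\"ahler structures when the curvature is strongly negative, and by Zheng
\cite{Zhe95} in complex dimension two. In higher dimensions the known
results require more than negative sectional curvature. To our knowledge, it
was open even whether a manifold as in the conjecture can move in a
nontrivial family.

B.-L. Chen and X. Yang \cite{CY18} approached the conjecture under a purely
topological hypothesis. They proved that a compact K\"ahler manifold
homotopy equivalent to a closed negatively curved Riemannian manifold has
ample canonical bundle, and hence a K\"ahler--Einstein metric of negative
scalar curvature. Their proof goes through Gromov's K\"ahler hyperbolicity
\cite{Gro91}. Recent preprints extend the ampleness to compact Kobayashi
hyperbolic manifolds \cite{OAI26,QT26}, and show that K\"ahler hyperbolicity
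survives small deformations \cite{FW26}. These results also apply to
products of curves, so they do not decide whether the K\"ahler--Einstein
manifolds of Chen and Yang have moduli. Our main result says that they do
not.

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold of complex dimension $n\geq2$. Assume
that $X$ is homotopy equivalent to a closed Riemannian manifold with
negative sectional curvature or, more generally, that $X$ is aspherical and
$\pi_1(X)$ is Gromov hyperbolic. If $p:\cX\to B$ is a proper holomorphic
submersion over a connected complex space and one fibre of $p$ is
biholomorphic to $X$, then every fibre is biholomorphic to $X$. Moreover,
the projective manifold $X$ is defined over a number field.
\end{theorem}

\noindent No curvature condition is imposed on any K\"ahler metric, and the
other fibres are not assumed to be K\"ahler. Our second result is a
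finiteness theorem, in which $e(X)$ denotes the topological Euler
characteristic.

\begin{theorem}\label{finite}
Fix $n\geq2$ and $A>0$. Up to biholomorphism, there are only finitely many
$n$-dimensional manifolds $X$ as in Theorem \ref{main} which satisfy one of
the following conditions:
\begin{enumerate}
\item $K_X^n\leq A$;
\item $|e(X)|\leq A$ and $n\leq3$;
\item $|e(X)|\leq A$ and the cotangent bundle $\Omega^1_X$ is ample.
\end{enumerate}
In particular, only finitely many compact complex $n$-folds with
$|e(X)|\leq A$ admit a K\"ahler metric of negative sectional curvature.
\end{theorem}

Thus in every dimension $n\geq2$ a homotopy type contains only finitely many
negatively curved compact K\"ahler manifolds, up to biholomorphism, and none
of them can be deformed. We do not prove the uniqueness predicted by the
conjecture, nor the vanishing of $H^1(X,T_X)$.

The proof of Theorem \ref{main} uses no harmonic maps. By the theorem of
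Chen and Yang, it suffices to study families over algebraic curves. Since
$\Out(\pi_1(X))$ is finite, we can show that after a finite base change the
compactified total space retracts onto $X$. The $L^2$ holomorphic $n$-forms
on the universal covering of $X$ then give rise to such forms on a covering
of the total space. The main new step, Proposition \ref{rankone}, is that
all these forms are proportional. It is proved with a Monge--Amp\`ere
equation on the covering, and it needs no information on the singular
fibres. For $1$-forms, proportionality is the $L^2$ Castelnuovo--de Franchis
argument of Gromov and Arapura--Bressler--Ramachandran \cite{Gro89,ABR92}.

\section{Background materials}

Manifolds are connected. We normalize $d^c$ so that
$dd^c=\sqrt{-1}\,\partial\bar\partial$. A form or a bundle and its pull-back
to a covering are denoted by the same letter. Norms on a covering of a
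compact manifold are taken with respect to metrics pulled back from the
base.

\subsection{K\"ahler hyperbolic manifolds}

\begin{definition}[\cite{Gro91}]
A compact complex manifold $X$ is \emph{K\"ahler hyperbolic} if it has a
K\"ahler form $\omega_X$ whose pull-back to the universal covering $\tX$ is
the differential of a bounded $1$-form.
\end{definition}

A closed negatively curved manifold is aspherical and has hyperbolic
fundamental group. An aspherical compact K\"ahler manifold with hyperbolic
fundamental group is K\"ahler hyperbolic \cite[0.3.A]{Gro91}. So the next
theorem applies to all manifolds in Theorem \ref{main}. Parts (1) and (2)
are due to Gromov \cite{Gro91}, and part (3) is \cite[Theorem~2.11]{CY18}.

\begin{theorem}\label{KH}
Let $X$ be a K\"ahler hyperbolic manifold of dimension $n$.
\begin{enumerate}
\item There is a nonzero $L^2$ holomorphic $n$-form on $\tX$, and
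$(-1)^{n-p}\chi(X,\Omega_X^p)>0$ for $0\leq p\leq n$.
\item $X$ is Kobayashi hyperbolic.
\item $K_X$ is ample.
\end{enumerate}
\end{theorem}

\subsection{Hyperbolic groups}\label{groups}

In a torsion-free hyperbolic group, each nontrivial abelian subgroup lies in
a unique maximal cyclic subgroup, and each maximal cyclic subgroup is its
own normalizer \cite{Gro87}. In particular the centre is trivial unless the
group is cyclic. The following fact is also well known
\cite[5.4.A]{Gro87}. It is the place where the hypothesis $n\geq2$ is
needed.

\begin{lemma}\label{out}
Let $X$ be as in Theorem \ref{main} and $\Gamma=\pi_1(X)$. Then $\Gamma$ is
torsion-free and not cyclic, its centre is trivial, and $\Out(\Gamma)$ is
finite.
\end{lemma}

\begin{proof}
The first assertions hold because $X$ is a finite-dimensional $K(\Gamma,1)$
and $H_{2n}(\Gamma,\Z)=\Z$. By the theorems of Paulin and Rips
\cite{Pau91,BF95}, a hyperbolic group with infinite outer automorphism group
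splits nontrivially over a virtually cyclic subgroup $G$. In our case $G$
would be trivial or infinite cyclic. The vertex groups have infinite index,
so they are fundamental groups of noncompact aspherical $2n$-manifolds and
their $H_{2n}$ vanishes. The Mayer--Vietoris sequence would then embed
$H_{2n}(\Gamma,\Z)$ in $H_{2n-1}(G,\Z)=0$.
\end{proof}

\subsection{Analysis on Galois coverings}

Let $(W,\omega)$ be a compact K\"ahler manifold of dimension $m$, and let
$\hW\to W$ be a Galois covering with infinite group $\Gamma$. We recall the
$L^2$ Hodge theory of complete K\"ahler manifolds (see \cite[\S1]{Gro91}). A
closed $L^2$ form differs from its harmonic projection by an $L^2$ limit of
differentials of compactly supported forms. Harmonic $L^2$ forms are closed,
and their $(p,q)$-components are harmonic. An $L^2$ form of type $(p,0)$ is
harmonic if and only if it is holomorphic.

We call a smooth form $\alpha$ on $\hW$, or a smooth section of a bundle
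pulled back from $W$, \emph{square summable} if
\[
\sum_{\gamma\in\Gamma}\|\gamma^*\alpha\|^2_{C^k(K)}<\infty
\]
for all $k$ and all compact $K\subset\hW$. Harmonic $L^2$ forms are square
summable by interior elliptic estimates.

\begin{lemma}\label{MA}
Let $\eps>0$ and let $F\geq0$ be a smooth function on $\hW$ with compact
support. There is a smooth function $u$ on $\hW$, bounded in $C^3$, such that
\begin{equation}\label{eq:MA}
\omega_u:=\omega+dd^cu>0,\qquad \omega_u^m=e^{\eps u+F}\omega^m .
\end{equation}
Moreover $u\leq0$, and $u$ tends to $0$ at infinity.
\end{lemma}

\begin{proof}
Cheng and Yau \cite[Theorem~4.4]{ChY80} solve \eqref{eq:MA} on any complete
K\"ahler manifold of bounded geometry, for any $\eps>0$ and any $F$ which is
bounded together with its derivatives. Their solution is bounded together
with its derivatives. This gives $u$.

A bounded $C^2$ solution $w$ of \eqref{eq:MA} with $F=0$ must vanish.
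Indeed, Omori's maximum principle applied to $w$ and to $-w$ gives
$e^{\eps\sup w}\leq1\leq e^{\eps\inf w}$. Now let $x_k\to\infty$ in $\hW$,
and write $x_k=\gamma_ky_k$ with $y_k$ in a fixed compact set. On any given
compact set, $F\circ\gamma_k$ vanishes for large $k$. Hence every
subsequence of $u\circ\gamma_k$ has a further subsequence converging in
$C^2_{\rm loc}$ to such a solution $w$. It follows that $u(x_k)\to0$.

If $u$ were positive somewhere, it would therefore have a positive maximum.
At that point $e^{\eps u+F}\leq1$ by \eqref{eq:MA}, which is impossible.
\end{proof}

\section{The proof of Theorem \ref{main}}

By a \emph{fibration over a curve} we mean a surjective morphism $f:W\to S$
with connected fibres from a projective manifold of dimension $n+1\geq2$ to
a smooth projective curve. Theorem \ref{main} will be deduced from the
following statement, in which the fundamental group need not be hyperbolic.

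\begin{theorem}\label{general}
Let $f:W\to S$ be a fibration over a curve, and let $X=f^{-1}(o)$ be a
smooth fibre. Suppose that $X$ is aspherical and K\"ahler hyperbolic, and
that $\pi_1(X)\to\pi_1(W)$ has a left inverse. Then every smooth fibre $X_t$
of $f$ is birational to $X$.
\end{theorem}

We fix some notation for the proof. Put $\Gamma=\pi_1(X)$, an infinite
torsion-free group. Since $X$ is a $K(\Gamma,1)$, the left inverse is
induced by a map $r:W\to X$. By homotopy extension and smoothing, we may
assume that $r$ is smooth and $r|_X=\mathrm{id}$. Let $\hW\to W$ be the
pull-back of $\tX\to X$ by $r$. It is a connected Galois covering with group
$\Gamma$. It contains $\tX$ as the preimage of $X$, and $r$ lifts to an
equivariant retraction $\hat r:\hW\to\tX$. Let $V$ be the space of $L^2$
holomorphic $n$-forms on the $(n+1)$-dimensional manifold $\hW$.

The first step is an $L^2$ version of a familiar argument for invariant
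cohomology classes.

\begin{lemma}\label{exist}
$V\neq0$.
\end{lemma}

\begin{proof}
By Theorem \ref{KH} there is an $L^2$ holomorphic $n$-form $\sigma\neq0$ on
$\tX$. It is closed and square summable, hence so is
$\sigma'=\hat r^*\sigma$. Let $\alpha$ be the harmonic projection of
$\sigma'$ for a K\"ahler metric pulled back from $W$. The series
\[
\Psi=\sum_{\gamma\in\Gamma}\gamma^*\bigl((\sigma'-\alpha)\wedge
\overline{\sigma'}\bigr)
\]
converges in $C^\infty_{\rm loc}$ and defines a closed $2n$-form on $W$. Let
$\theta$ be a $2$-form on $S$ of integral $1$. Then $f^*\theta$ is
Poincar\'e dual to $X$, and so
\[
\int_{\tX}(\sigma-\alpha)\wedge\bar\sigma=\int_X\Psi
=\int_W\Psi\wedge f^*\theta
=\int_{\hW}(\sigma'-\alpha)\wedge\overline{\sigma'}\wedge f^*\theta .
\]
The last integral vanishes, because $\overline{\sigma'}\wedge f^*\theta$ is
closed and $L^2$, while $\sigma'-\alpha$ is an $L^2$ limit of differentials
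of compactly supported forms. Therefore
\[
\int_{\tX}\alpha^{n,0}\wedge\bar\sigma=\int_{\tX}\sigma\wedge\bar\sigma\neq0,
\]
and $\alpha^{n,0}$ is a nonzero element of $V$.
\end{proof}

The next proposition is the heart of the paper. We prescribe a
Monge--Amp\`ere density of size $N$ on a small ball. Hyperbolicity of the
fibres bounds the $n+1$ eigenvalues of the resulting metric by $CN^{1/n}$ on
average. Two independent elements of $V$ would keep two eigenvalues bounded,
which makes the determinant too small. Playing a prescribed determinant
against integral bounds on traces is a device of Demailly \cite{Dem93} and
Popovici \cite{Pop16}. Step 1 below iterates Gromov's integration by parts
against a bounded primitive, in the manner of B\l ocki's estimates
\cite{Blo93}.

\begin{proposition}\label{rankone}
Any two forms $\sigma_1,\sigma_2\in V$ are linearly dependent at every point
of $\hW$.
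\end{proposition}

\begin{proof}
Fix a K\"ahler form $\omega$ on $W$. Let $\omega_X$ be a K\"ahler form on
$X$ with a bounded primitive on $\tX$. Pulling back by $\hat r$, we get
$r^*\omega_X=d\beta$ on $\hW$ with $\beta$ real and bounded. Since
$r|_X=\mathrm{id}$, there are a disc $\Delta\subset S$ around $o$,
consisting of regular values of $f$, and a constant $c>0$ such that
\begin{equation}\label{tame}
(r^*\omega_X)^{1,1}|_{X_t}\geq c\,\omega|_{X_t}\qquad(t\in\Delta).
\end{equation}
Let $\eta$ be the pull-back by $f$ of a nonzero semipositive $(1,1)$-form
with compact support in $\Delta$. We scale it so that $\eta\leq\omega$.

Suppose that $\sigma_1$ and $\sigma_2$ are independent at some point. They
are then independent on a dense open set. Choose a small coordinate ball
$U\Subset\hW$, with coordinates $z_1,\dots,z_{n+1}$, such that
$\eta\wedge\omega^n>0$ and $\sigma_1,\sigma_2$ are independent on
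$\overline U$. Write
\[
\sigma_k=\iota_{\xi_k}(dz_1\wedge\dots\wedge dz_{n+1})\qquad(k=1,2).
\]
After shrinking $U$, we can complete $\xi_1,\xi_2$ to a holomorphic frame
$\xi_1,\dots,\xi_{n+1}$ near $\overline U$. Fix a ball $U'\Subset U$ and a
function $b\in C_c^\infty(U)$ with $0\leq b\leq1$ and $b=1$ on $U'$.

For $N\geq1$, Lemma \ref{MA} provides $u=u_N\leq0$, tending to $0$ at
infinity, with $\omega_u>0$ and
\begin{equation}\label{eqN}
\omega_u^{n+1}=e^{u/N}(1+Nb)\,\omega^{n+1}.
\end{equation}
Below, $C$ denotes positive constants independent of $N$, and integrals are
over $\hW$ unless indicated otherwise.

\smallskip
\noindent\emph{Step 1. We have}
\begin{equation}\label{L1}
\int_U|u|\,\omega^{n+1}\leq CN^{1/n}.
\end{equation}
The function $v=\max(-u-1,0)$ is Lipschitz with compact support. If $R$ is a
smooth closed $(n,n)$-form and $q\geq2$ is an integer, Stokes' theorem gives
\begin{equation}\label{parts}
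\begin{split}
(q-1)\int v^{q-2}\,dv\wedge d^cv\wedge R
&=-\int d(v^{q-1})\wedge d^cu\wedge R\\
&=\int v^{q-1}\,dd^cu\wedge R .
\end{split}
\end{equation}
For $0\leq j\leq n-1$, put $q=n+1-j$ and
\[
R_j=\eta\wedge\omega_u^j\wedge\omega^{n-1-j},\qquad
I_j=\int v^{q}\,\omega\wedge R_j .
\]
The form $R_j$ is closed and positive. The product of $\eta$ with a
$2n$-form depends only on the restriction of that form to the fibres. Hence
\eqref{tame} gives $c\,\omega\wedge R_j\leq d\beta\wedge R_j$. Also
$\sqrt{-1}\,\beta^{1,0}\wedge\beta^{0,1}\leq C\omega$, since $\beta$ is
bounded. Stokes' theorem and the Cauchy--Schwarz inequality for the positive
form $R_j$ yield
\[
\begin{split}
cI_j&\leq\int v^q\,d\beta\wedge R_j
=-q\int v^{q-1}\,dv\wedge\beta\wedge R_j\\
&\leq CI_j^{1/2}\Bigl(\int v^{q-2}\,dv\wedge d^cv\wedge R_j\Bigr)^{1/2}.
\end{split}
\]
Thus
\begin{equation}\label{poincare}
I_j\leq C\int v^{q-2}\,dv\wedge d^cv\wedge R_j .
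\end{equation}
For $j\leq n-2$, we combine this with \eqref{parts} and
$dd^cu\leq\omega_u$ to obtain $I_j\leq CI_{j+1}$.

For $j=n-1$ we have $q=2$. Put
$\Theta=\sum_{k=0}^n\omega_u^k\wedge\omega^{n-k}$. Then
$R_{n-1}\leq\omega\wedge\omega_u^{n-1}\leq\Theta$. By \eqref{eqN} and
$u\leq0$,
\[
dd^cu\wedge\Theta=\omega_u^{n+1}-\omega^{n+1}\leq Nb\,\omega^{n+1}.
\]
So \eqref{poincare} and \eqref{parts} give
\[
I_{n-1}\leq C\int dv\wedge d^cv\wedge\Theta
=C\int v\,dd^cu\wedge\Theta\leq CN\int_Uv\,\omega^{n+1}.
\]
Since $\omega^{n+1}\leq C\eta\wedge\omega^n$ on $U$, H\"older's inequality
now shows that
\[
\Bigl(\int_Uv\,\omega^{n+1}\Bigr)^{n+1}\leq CI_0\leq CI_{n-1}
\leq CN\int_Uv\,\omega^{n+1}.
\]
As $|u|\leq v+1$, this proves \eqref{L1}.

\smallskip
\noindent\emph{Step 2. Two trace estimates.} The $(n,n)$-form
\[
T=(\sqrt{-1})^{n^2}(\sigma_1\wedge\bar\sigma_1+\sigma_2\wedge\bar\sigma_2)
\]
is closed, positive and integrable on $\hW$. Define nonnegative functions
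$\lambda$ and $\tau$ by
\[
\omega_u\wedge\omega^n=\lambda\,\omega^{n+1},\qquad
\omega_u\wedge T=\tau\,\omega^{n+1}.
\]
By \eqref{L1},
\begin{equation}\label{lambda}
\int_{U'}\lambda\,\omega^{n+1}\leq\int b\,\omega_u\wedge\omega^n
=\int b\,\omega^{n+1}+\int u\,dd^cb\wedge\omega^n\leq CN^{1/n}.
\end{equation}
For each fixed $N$, the function $u$ is bounded in $C^2$. Hence
$d^cu\wedge T$ and its differential $dd^cu\wedge T$ are integrable. Since
$\hW$ is complete, Gaffney's form of Stokes' theorem gives
$\int dd^cu\wedge T=0$. Therefore
\begin{equation}\label{tau}
\int_{U'}\tau\,\omega^{n+1}\leq\int\omega_u\wedge T=\int\omega\wedge T\leq C.
\end{equation}

\smallskip
\noindent\emph{Step 3. The determinant.} On $U'$ we have
$|\xi_k|^2_{\omega_u}\leq C\lambda$ for all $k$. Moreover $\omega_u\wedge T$
is the product of $|\xi_1|^2_{\omega_u}+|\xi_2|^2_{\omega_u}$ with a fixed
volume form, so $|\xi_k|^2_{\omega_u}\leq C\tau$ for $k=1,2$. The
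determinant of a positive Hermitian matrix is at most the product of its
diagonal entries. Applying this to the matrix of $\omega_u$ in the frame
$(\xi_k)$ and using \eqref{eqN}, we find
\[
Ne^{u/N}\leq C\,\tau^2\lambda^{n-1}\qquad\text{on }U'.
\]
Take logarithms and average over $U'$ with respect to $\omega^{n+1}$. The
average of $u/N$ is at least $-C$ by \eqref{L1}. By concavity of the
logarithm, \eqref{lambda} and \eqref{tau}, we obtain
\[
\log N\leq C+\frac{n-1}{n}\log N .
\]
This is false for large $N$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{general}]
We contract $W$ by means of Poincar\'e series, a method used by Gromov
\cite[\S3]{Gro91} and Koll\'ar \cite{Kol95}.

The subsheaf of $\Omega^n_{\hW}$ generated by $V$ is coherent and
$\Gamma$-invariant, so it descends to a subsheaf
$\mathcal E\subset\Omega^n_W$. By Lemma \ref{exist} and Proposition
\ref{rankone}, $\mathcal E$ has rank one. Hence
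$\mathcal E=\mathcal I\cdot\mathcal L$, where
$\mathcal L=\mathcal E^{**}\subset\Omega^n_W$ is invertible and $\mathcal I$
is an ideal sheaf. Choose a birational morphism $\mu:W'\to W$ from a
projective manifold such that
$\mathcal I\cdot\mathcal O_{W'}=\mathcal O_{W'}(-E)$ is invertible. Put
$L=\mu^*\mathcal L\otimes\mathcal O_{W'}(-E)$ and $\hW'=W'\times_W\hW$.

Each $\sigma\in V$ defines a holomorphic section $s_\sigma$ of $L$ on
$\hW'$, and these sections have no common zero. They are square summable. To
see this, work in local frames over a small open subset of $W'$. There one
coefficient of $(\gamma^*\sigma)\circ\mu$ is the product of
$\gamma^*s_\sigma$ with a holomorphic function $\varphi\not\equiv0$ which
does not depend on $\gamma$. Division by $\varphi$ is continuous for locally
uniform convergence, and $\sigma$ is square summable.

Consequently, for $k\geq2$ the series $\sum_\gamma\gamma^*s_\sigma^{k}$
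converges to a section of $L^k$ on $W'$. Given $x\in\hW'$, choose $\sigma$
with $s_\sigma(x)\neq0$ and put $c_\gamma=(\gamma^*s_\sigma)(x)\in
L_x\cong\C$. The sequence $(c_\gamma)$ is a nonzero element of
$\ell^2(\Gamma)$. The meromorphic function
\[
\sum_\gamma\frac{c_\gamma^2z^2}{1-c_\gamma z}
\]
on $\C$ has a pole, so one of its Taylor coefficients
$\sum_\gamma c_\gamma^k$, $k\geq2$, is nonzero. Thus the stable base locus
of $L$ is empty, and $L$ is semi-ample. Let $g:W'\to Y$ be the associated
morphism with connected fibres onto a normal projective variety, so that a
power $L^m$ is the pull-back of an ample line bundle. There is a nonzero map
$L\to\mu^*\Omega^n_W\to\Omega^n_{W'}$. By Bogomolov's theorem \cite{Bog79},
an invertible subsheaf of $\Omega^n$ on a projective manifold has Iitaka
dimension at most $n$. Hence $\dim Y\leq n$.

We claim that the covering $\hW'\to W'$ is trivial over each reduced fibre
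$F$ of $g$. Let $\widehat F$ be a connected component of the preimage of
$F$, and choose $\sigma$ such that $s_\sigma$ does not vanish identically on
$\widehat F$. A trivialization of $L^m|_F$ turns $s_\sigma^m$ into a nonzero
holomorphic function on $\widehat F$ which tends to $0$ at infinity. Its
modulus attains a maximum, so the function is constant and $\widehat F$ is
compact. The stabilizer of $\widehat F$ in $\Gamma$ is then finite, hence
trivial. This proves the claim.

Since $F$ is a deformation retract of a neighbourhood and $g$ is proper, $Y$
is covered by open sets $O$ such that the covering is trivial over
$g^{-1}(O)$. The transition functions are constant on the connected fibres
of $g$, so they define a principal $\Gamma$-bundle over $Y$. As $X$ is a
$K(\Gamma,1)$, this bundle is classified by a continuous map $h:Y\to X$, and
$h\circ g$ is homotopic to $r\circ\mu$.

Let $X_t$ be a smooth fibre of $f$ and $X'_t\subset W'$ its strict
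transform. Since $X_t$ is homologous to $X$ in $W$,
\[
h_*g_*[X'_t]=r_*[X_t]=[X]\quad\text{in }H_{2n}(X,\Z)=\Z\,[X].
\]
Hence $\dim Y=n$, and $g:X'_t\to Y$ is generically finite of a degree which
divides $1$. So every smooth fibre, including $X$, is birational to $Y$.
\end{proof}

To apply Theorem \ref{general}, we have to extend a homomorphism of
fundamental groups across the singular fibres.

\begin{lemma}\label{meridian}
Let $f:W\to S$ be a fibration over a curve, and let $D\subset W$ be a simple
normal crossing divisor contained in a finite union of fibres. Let
$\rho:\pi_1(W\setminus D)\to\Gamma$ be a homomorphism to a torsion-free
hyperbolic group. If the fundamental group of a general fibre has non-cyclic
image, then $\rho$ factors through $\pi_1(W)$.
\end{lemma}

\begin{proof}
We may delete from $D$ all components whose meridians are killed by $\rho$,
since $\rho$ descends to the complement of the remaining ones. Suppose that
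$D$ is still nonempty, and let $D'=\bigcup D_i$ be a connected component of
$D$.

Call a coordinate polydisc $P$ centred on $D'$ \emph{adapted} if $P\cap D$
is a union of coordinate hyperplanes. Then $\pi_1(P\setminus D)$ is abelian
and has nontrivial image under $\rho$. By compactness, $D'$ can be covered
by adapted polydiscs $P_1,\dots,P_l$ so small that any two which meet lie in
a common adapted polydisc. Put $U=\bigcup P_a$. This set is connected, and
so is $U\setminus D$.

Let $\mathcal P\to W\setminus D$ be the principal $\Gamma$-bundle defined by
$\rho$. For $y\in\mathcal P$ over $P_a\setminus D$, the stabilizer of the
component of $\mathcal P|_{P_a\setminus D}$ through $y$ is a nontrivial
abelian subgroup of $\Gamma$. Let $Z(y)$ be the maximal cyclic subgroup
containing it. It does not depend on $a$, because the stabilizers for two
choices of $a$ lie in the stabilizer for a common adapted polydisc. Thus
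$Z(y)$ is locally constant in $y$, and
$Z(\gamma y)=\gamma Z(y)\gamma^{-1}$. The stabilizer of the component of
$\mathcal P|_{U\setminus D}$ through $y$ therefore normalizes $Z(y)$. By
\S\ref{groups}, it is contained in $Z(y)$.

We have shown that $\rho(\pi_1(U\setminus D))$ is infinite cyclic. This gives
a class in $H^1(U\setminus D,\Z)$ with a nonzero value $m_i$ on the meridian
of each $D_i$. By the residue sequence
\[
H^1(U\setminus D,\Z)\longrightarrow\bigoplus_i\Z\,D_i
\longrightarrow H^2(U,\Z),
\]
the divisor $G=\sum m_iD_i$ is cohomologically trivial on $U$.

Let $\Sigma\subset W$ be a surface cut out by general very ample divisors.
The fibres of $\Sigma\to S$ are connected. The divisor $G|_\Sigma$ is
nonzero and is supported in one fibre, and $(G|_\Sigma)^2=0$ because its
support lies in $U$. By Zariski's lemma \cite[III.8.2]{BHPV}, $G|_\Sigma$ is
a rational multiple of the whole fibre. Each component of the corresponding
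fibre of $f$ meets $\Sigma$ in a curve lying on no other component. Hence
$D'$ is the support of a whole fibre of $f$. But then $U\setminus D$
contains all nearby fibres, and their fundamental groups have cyclic image.
This contradicts the hypothesis.
\end{proof}

\begin{proposition}\label{algebraic}
Let $p:\cX\to B$ be a smooth projective morphism over a connected
quasi-projective complex scheme. If one fibre satisfies the hypotheses of
Theorem \ref{main}, then all fibres over points of $B(\C)$ are isomorphic.
\end{proposition}

\begin{proof}
The fibres are projective and mutually diffeomorphic. So they all satisfy
the hypotheses of Theorem \ref{main}, and they have ample canonical bundles
by Theorem \ref{KH}. Two birational projective manifolds with ample
canonical bundles are isomorphic, since they have the same canonical ring.
It is therefore enough to prove that the fibres are birational.

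Any two points of $B$ are joined by a chain of irreducible curves. After
normalizing and passing to affine open subsets, we may assume that $B$ is a
smooth affine curve. Let $X$ be a fibre and $\Gamma=\pi_1(X)$. Since
$\pi_2(B)=0$, there is an exact sequence
\[
1\longrightarrow\Gamma\longrightarrow\pi_1(\cX)\longrightarrow\pi_1(B)
\longrightarrow1 .
\]
By Lemma \ref{out}, we may replace $B$ by a finite \'etale covering so that
the monodromy $\pi_1(B)\to\Out(\Gamma)$ is trivial. Then $\pi_1(\cX)$ acts
on $\Gamma$ by inner automorphisms. As the centre of $\Gamma$ is trivial,
this action is a homomorphism
\[
\rho:\pi_1(\cX)\to\operatorname{Inn}(\Gamma)=\Gamma
\]
which restricts to the identity on $\Gamma$.

By resolution of singularities, $p$ extends to a fibration $f:W\to S$ over
the smooth completion $S$ of $B$, such that
$W\setminus\cX=f^{-1}(S\setminus B)$ is a simple normal crossing divisor. By
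Lemma \ref{meridian}, $\rho$ factors through $\pi_1(W)$. So
$\pi_1(X)\to\pi_1(W)$ has a left inverse, and Theorem \ref{general} applies.
\end{proof}

\begin{proof}[The proof of Theorem \ref{main}]
By Theorem \ref{KH}, there is $m\geq2$ such that $|mK_X|$ embeds $X$ in a
projective space $\PP^k$. Let $H$ be the open subscheme of the Hilbert
scheme of $\PP^k$ which parametrizes smooth connected subvarieties with the
Hilbert polynomial of $X$. It is quasi-projective and defined over $\Q$. Let
$H_0$ be the connected component of $H_\C$ containing $X$. By Proposition
\ref{algebraic}, every point of $H_0(\C)$ represents a manifold isomorphic
to $X$. Since $H_0$ has a $\overline\Q$-point, $X$ is defined over a number
field.

Now let $p:\cX\to B$ be as in the theorem, with fibres $X_t$, and put
$B_0=\{t\in B: X_t\cong X\}$. We show that $B_0$ is open and closed.

Let $t\in B_0$. By Kodaira vanishing and Grauert's base change theorem, the
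sections of $mK_{X_t}$ extend to the nearby fibres and embed them in
$\PP^k$. This gives a continuous map from a neighbourhood of $t$ to
$H_0(\C)$. Hence $B_0$ is open.

Closedness follows from a known normal family argument (see
\cite{Wr77,LRW25}), which we recall. Let $t_j\to t$ with $t_j\in B_0$, and
choose biholomorphisms $g_j:X_{t_j}\to X$. Cover $X_t$ by finitely many
charts of $\cX$ in which $p$ is a projection. In these charts the $g_j$ are
holomorphic maps from fixed polydiscs to the compact Kobayashi hyperbolic
manifold $X$. So a subsequence converges to a holomorphic map $g:X_t\to X$.
In a differentiable trivialization of the family the convergence is uniform,
so $g$ has degree one. In particular its Jacobian does not vanish
identically in any chart. By Hurwitz's theorem the Jacobian vanishes
nowhere. Thus $g$ is a covering of degree one, and $t\in B_0$.
\end{proof}

\begin{remark}
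Theorem \ref{main} fails for curves. It also fails for products of curves of
genus at least two, which are aspherical and K\"ahler hyperbolic. Finally,
smooth hypersurfaces of high degree in a compact ball quotient of dimension
at least three have hyperbolic fundamental group and have moduli. So
asphericity cannot be omitted, and rigidity, unlike the ampleness in
\cite{CY18}, does not pass to submanifolds.
\end{remark}

\section{Finiteness of negatively curved K\"ahler manifolds}

To deduce Theorem \ref{finite} from rigidity, we bound the canonical volume
by the Euler characteristic. The bound is a combination of known relations
between Chern numbers.

\begin{proposition}\label{chern}
Let $X$ be a K\"ahler hyperbolic manifold of dimension $n\geq2$. If $n=2$,
then $K_X^2\leq3|e(X)|$. If $n=3$, then $K_X^3\leq64|e(X)|$. If
$\Omega^1_X$ is ample, then
\[
K_X^n\leq\Bigl(\frac{n(3n-1)}{2}\Bigr)^{n-1}|e(X)| .
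\]
\end{proposition}

\begin{proof}
Put $a_i=c_i(\Omega^1_X)\cdot K_X^{n-i}$ and
$h_p=(-1)^{n-p}\chi(X,\Omega^p_X)$. Then $a_1=K_X^n$. The numbers $h_p$ are
positive by Theorem \ref{KH}, and so
\[
\sum_{p=0}^nh_p=(-1)^ne(X)=a_n=|e(X)| .
\]
Since $K_X$ is ample, Yau's inequality \cite{Yau77} gives
$a_1\leq\frac{2(n+1)}{n}a_2$. This settles the case $n=2$. For $n=3$, the
Riemann--Roch theorem gives $a_2=24h_3$, and hence
$a_1\leq64h_3\leq64|e(X)|$.

In any dimension, the identity of Libgober and Wood \cite{LW90} reads
\[
\sum_{p=0}^n\Bigl(p-\frac n2\Bigr)^2h_p=\frac n{12}\,a_n+\frac16\,a_{n-1}.
\]
The left side is at most $n^2a_n/4$. Therefore
$a_{n-1}\leq\frac12n(3n-1)a_n$.

Ross and Toma \cite{RT} proved that if $E$ is an ample vector bundle of rank
at least $n$ on a projective $n$-fold and $L$ is an ample line bundle, then
the positive numbers $c_i(E)\cdot L^{n-i}$, $0\leq i\leq n$, form a
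log-concave sequence. When $\Omega^1_X$ is ample, this shows that
$a_{i-1}/a_i\leq a_{n-1}/a_n$ for $2\leq i\leq n$. Multiplying these
inequalities gives $a_1\leq(a_{n-1}/a_n)^{n-1}a_n$, and the last assertion
follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{finite}]
By Proposition \ref{chern}, cases (2) and (3) reduce to case (1). By the
theorem of Koll\'ar and Matsusaka \cite{KM83}, projective $n$-folds with
$K_X$ ample and $K_X^n\leq A$ form a bounded family. That is, they all occur
as fibres of finitely many smooth projective morphisms over connected
quasi-projective bases. By Proposition \ref{algebraic}, each of these
morphisms has, up to isomorphism, at most one fibre satisfying the
hypotheses of Theorem \ref{main}. This proves case (1).

Finally, a K\"ahler metric of negative sectional curvature has negative
holomorphic bisectional curvature. The cotangent bundle is then Griffiths
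positive, hence ample, and case (3) applies.
\end{proof}

\end{document}
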